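\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{lemma*}{Lemma A\!\!}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\C}{\mathbb C}
\newcommand{\fr}{\mathfrak}
\newcommand{\J}{\mathcal J}

\begin{document}

\title{Singular invariant forms on real spherical spaces\\
The closure theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a real reductive group and $H$ a reductive subgroup with an open orbit on the real flag manifold of $G$. Integration over the open orbits produces holomorphic families of $H$-invariant forms on the principal series. We prove that every $H$-invariant form, on any irreducible representation, is induced on a subquotient by Taylor coefficients of these families. This applies to the trilinear forms on arbitrary representations of $SO_0(1,n)$, and to the symmetry breaking operators of all pairs with finite multiplicities. As a consequence, a Schwartz function on $H\backslash G$ is determined by its integrals over the generic horospheres.
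\end{abstract}

\section*{Introduction}

This article starts from J.-L. Clerc's classification \cite{c1,c2} of the invariant trilinear forms for three scalar principal series of $SO_0(1,n)$, $n\geq 4$. An integral over the triples of distinct points of the sphere \cite{co} gives, after analytic continuation and normalization, a holomorphic family $\widetilde{\mathcal K}^{\boldsymbol\lambda}$ of such forms. Where the family does not vanish, it spans the space of invariant forms. Where it vanishes, that space has dimension 2 or 3, and a long discussion by cases finds a basis among the first and second derivatives of the family. As noticed in \cite{c2}, all the forms therefore lie in the \emph{closure} of the generic family, in the sense of Oshima. Our purpose is to prove a general law of this kind, for all representations and all reductive pairs with finite multiplicities.

Let $G$ be a real reductive algebraic group, $K$ a maximal compact subgroup, $P=MAN$ a minimal parabolic subgroup and $H$ a reductive algebraic subgroup (see section 1 for the conventions). Assume that $X=H\backslash G$ is \emph{real spherical}, that is, some double coset $HgP$ is open. This is the condition for finite multiplicities \cite{ko}. It holds for symmetric spaces, for $SO_0(1,n)^3$ modulo the diagonal, and for the spaces governing the restrictions from $GL(n+1)$ to $GL(n)$, from $SO(p+1,q)$ to $SO(p,q)$ and from $U(p+1,q)$ to $U(p,q)$.

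The open double cosets carry kernels $F_\lambda b$ which are left $H$-invariant and, on the right, $N$-invariant, $M$-finite and homogeneous of degree $\lambda$ under $A$. These kernels define invariant forms $\mathcal K^\lambda_b$ on the principal series. The matrix coefficients of these forms are the \emph{Eisenstein integrals}
\[
E(\lambda,b,\varphi)(x)=\int_K (F_\lambda b)(xk)\,\varphi(k)\,dk ,
\]
where $\varphi$ is a $K$-finite function on $K$. Division by $\Gamma$ factors gives entire families $\widetilde{\mathcal K}^\lambda_b$ and $\widetilde E(\lambda,b,\varphi)$.

Let $\mathcal A(X)$ be the space of smooth functions on $X$ which are finite under $K$ and under the center $\mathcal Z(\fr g)$ of the enveloping algebra. No growth condition is imposed. Our main theorem reads as follows.

\begin{theorem*}\label{closure}
Every function in $\mathcal A(X)$ is a finite sum of Taylor coefficients
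\[
\partial_\lambda^\alpha\,\widetilde E(\lambda,b,\varphi)\big|_{\lambda=\lambda_0}\ .
\]
\end{theorem*}

Two consequences are drawn in section 6. A \emph{thickened principal series} is a finite sum of spaces of jets, with respect to $\lambda$, of principal series.

\begin{theorem*}\label{forms}
Let $T\neq 0$ be a continuous $H$-invariant form on an irreducible Casselman--Wallach representation $V$. There are a submodule $I'$ of the $K$-finite vectors of a thickened principal series, and a surjective $(\fr g,K)$-map $q:I'\to V_K$, such that $T\circ q$ is the restriction of a sum of Taylor coefficients of the families $\widetilde{\mathcal K}^\lambda_b$.
\end{theorem*}

\begin{theorem*}\label{radon}
A Schwartz function on $X$ is determined by its integrals over the horospheres $H\backslash HgNk$, where $HgP$ is open and $k\in K$.
\end{theorem*}

Theorem \ref{closure} shows in particular that the discrete series of $X$ are obtained from the open orbit integrals. Theorem \ref{forms} also has a version for reducible representations (Theorem \ref{forms2}). It covers the \emph{sporadic} symmetry breaking operators of Kobayashi--Speh \cite{ks2} and Frahm--Weiske \cite{fw}. These are not residues of a family on the principal series on which they act, so that one cannot keep to a single principal series in general. They do come from the open orbits, once all the families and their subquotients are allowed.

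Theorem \ref{closure} is a local counterpart of Franke's theorem on automorphic forms \cite{fra}, with no cuspidal data. For \emph{symmetric} spaces, results of this nature are due to van den Ban--Schlichtkrull \cite{bs2} and Delorme--Souaifi \cite{ds}, and the injectivity of the Fourier and horospherical transforms to \cite{bs1,ku}. Those proofs rest on the decomposition $G=HAK$ and on the harmonic analysis built upon it. For real spherical spaces, the families were studied by Gourevitch--Sahi--Sayag \cite{gss} and Frahm \cite{f}, and the invariant forms for generic parameters were determined by Kuit--Sayag \cite{kus}. The subrepresentation theorem of Kr\"otz--Schlichtkrull \cite{krs} embeds $V$ in a principal series, but does not construct $T$. Outside the symmetric case, the published results known to us for singular parameters treat particular pairs, as in \cite{c2,fw,ks1,ks2}.

The triple product suggests why the theorem should hold. An element of $\mathcal A(X)$ is determined by its Taylor series in the directions transverse to the compact orbit $H\backslash HK$. For the triple product these directions are the triples of vectors of $\mathbb R^n$ with sum $0$, that is, triangles. To leading order, the differential equations prescribe the lengths of the three sides. So the solutions should be counted by the \emph{complex} triangles with given sides. On the other hand, for large real $\lambda$ the integral over an open orbit concentrates at a critical point of the kernel, and such a point is a \emph{real} triangle. In the domain of convergence the triangle inequalities hold, so all the complex triangles are real and no solution is missed.

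The proof makes this count for a general pair. The reality statement (section 3) comes from the theory of Kempf and Ness \cite{kn}. It is reminiscent of Varchenko's count of critical points for a real arrangement of hyperplanes \cite{v}. The derivatives at the base point, which play the role of the $K$-coefficients of \cite{c1,c2}, form a torsion free module over a polynomial subalgebra of $\mathcal Z(\fr g)$ (section 4). Laplace's method then settles the generic eigenvalues, and the Artin--Rees lemma settles all singular eigenvalues at once (section 5). No analysis on the non open orbits is required.

Two related questions are left open. We do not treat non reductive subgroups $H$, and we do not describe the image of the transform in Theorem \ref{radon}, which would be a Paley--Wiener theorem for $X$.

\bigskip
\centerline{\bf Summary}
\medskip

{\bf 1. The open double cosets}

{\bf 2. The holomorphic families $\widetilde{\mathcal K}^\lambda_b$}

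{\bf 3. The critical points of the kernel $F_\lambda$}

\hskip 1cm {\bf 3.1} The real points

\hskip 1cm {\bf 3.2} The complex points

{\bf 4. The module $\J$}

{\bf 5. The closure theorem}

\hskip 1cm {\bf 5.1} The generic case

\hskip 1cm {\bf 5.2} The singular case

{\bf 6. Invariant forms and the horospherical transform}

{\bf Appendix}

\section{The open double cosets}

Let $\mathbf G$ be a connected reductive group of complex matrices, stable under complex conjugation and transposition, and let $G$ be an open subgroup of $\mathbf G(\mathbb R)$. Let $H\subset G$ be a subgroup which is stable under transposition and open in $\mathbf H(\mathbb R)$, where $\mathbf H$ is its Zariski closure. Any reductive algebraic subgroup can be put in this position.

Let $K$ be the group of orthogonal matrices in $G$, and let $\fr g=\fr k\oplus\fr s$ be the Cartan decomposition, with $\fr a\subset\fr s$. The form $B(Y,Y')=\operatorname{tr}(YY')$ is used to identify vector spaces with their duals. Put
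\[
L=H\cap K,\qquad \fr q=\fr h^\perp,\qquad \fr v=\fr s\cap\fr q .
\]
Then $H=L\exp(\fr h\cap\fr s)$, and by \cite{mo} the map
\begin{equation}\label{mostow}
\fr v\times_L K\longrightarrow X,\qquad (Y,k)\longmapsto H\exp(Y)k
\end{equation}
is an analytic diffeomorphism.

Let $\fr p=\fr m+\fr a+\fr n$, and let $\mathcal O$ be the set of $g\in G$ such that $\fr h+\Ad(g)\fr p=\fr g$. It is nonempty by assumption. It is the trace on $G$ of the Zariski open double coset $\mathbf Hg\mathbf P$. So it is dense, and it is a finite union of open double cosets $\Omega=HgP$.

For $g\in\mathcal O$, project $\Ad(g^{-1})\fr h\cap\fr p$ to $\fr a$ along $\fr m+\fr n$. The image does not depend on $g$, because $\mathbf P$ acts trivially on $(\fr p/(\fr m+\fr n))_\C$. Let $\fr a_X$ be its orthogonal complement in $\fr a$, and let $r=\dim\fr a_X$. The next statement belongs to the local structure theory of \cite{kks}. We include a proof.

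\begin{proposition}\label{semi}
There are regular functions $f_1,\dots,f_r$ on $\mathbf G$, nonnegative on $G$, and a basis $\mu_1,\dots,\mu_r$ of $\fr a_X$ made of dominant elements, such that
\[
f_j(hxman)=a^{\mu_j}f_j(x)\qquad (h\in H,\ x\in G,\ man\in P)
\]
and such that the zero set of $f_1\cdots f_r$ in $G$ is $G\setminus\mathcal O$.
\end{proposition}

\begin{proof}
The variety $\mathbf H\backslash\mathbf G$ is affine. The ideal of the complement of the open $\mathbf P$-orbit is nonzero, and it is stable under $P$ and under conjugation. So it contains a nonzero finite dimensional $M$-stable space of real $N$-fixed functions, on which $A$ acts by a character. Let $f_0$ be the sum of the squares of an orthonormal basis, for an $M$-invariant inner product. This is a nonzero eigenfunction of $\mathbf P$, so the open orbit is exactly $\{f_0\neq0\}$.

Fix $g\in\mathcal O$. The characters $\chi$ of $\mathbf P$ which are defined over $\mathbb R$ and trivial on $g^{-1}\mathbf Hg\cap\mathbf P$ have differentials spanning $\fr a_X$. Each gives a real regular function $f_\chi(hgp)=\chi(p)$ on the open double coset. For large $n$, the function $f_\chi^2f_0^n$ is regular on $\mathbf G$ and has the same zeros as $f_0$. The weights of these functions lie in $\fr a_X$ and span it. They are dominant, being weights of $N$-fixed vectors in finite dimensional representations. Extract a basis.
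\end{proof}

For $\lambda=\sum s_j\mu_j\in\fr a_{X,\C}$ define on $\mathcal O$
\[
F_\lambda=f_1^{s_1}\cdots f_r^{s_r},\qquad\text{and let}\qquad C=\Big\{\sum s_j\mu_j,\ s_j>0\Big\}.
\]

\begin{lemma}\label{xi}
Let $g\in\mathcal O$ and $\lambda\in\fr a$. The affine space $\Ad(g)(\lambda+\fr n)$ meets $\fr q$ if and only if $\lambda\in\fr a_X$. The intersection is then a single point $\xi_\lambda(g)$, given by
\[
B(\xi_\lambda(g),U)=\frac{d}{dt}\log F_\lambda(\exp(tU)g)\Big|_{t=0}\qquad(U\in\fr g).
\]
It is linear in $\lambda$, and $\xi_\lambda(hgp)=\Ad(h)\xi_\lambda(g)$ for $h\in H$, $p\in P$.
\end{lemma}

\begin{proof}
Recall that $\fr p^\perp=\fr n$. If a point of $\lambda+\fr n$ is orthogonal to $\Ad(g^{-1})\fr h\cap\fr p$, then $\lambda\in\fr a_X$. For $\lambda\in\fr a_X$, the displayed formula defines a point of the intersection, by the covariance of $F_\lambda$. It is the only one, since $\fr q\cap\Ad(g)\fr n=(\fr h+\Ad(g)\fr p)^\perp=0$.
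\end{proof}

\noindent{\bf Remark.} If $r=0$, then $f_0$ is constant and $\mathcal O=G$, and Lemma \ref{xi} gives $\fr v=0$. Then $X$ is compact, $AN$ acts trivially on it, and the theorems are immediate. We assume $r\geq1$.

\section{The holomorphic families $\widetilde{\mathcal K}^\lambda_b$}

Let $\mathcal B$ be the space of functions $b$ on $\mathcal O$ which are left $H$-invariant, right $AN$-invariant, continuous and right $M$-finite. For $g\in\mathcal O$, let $M_g$ be the image of $g^{-1}Hg\cap P$ under $man\mapsto m$. The map $b\mapsto b(g\,\cdot)$ identifies the elements of $\mathcal B$ supported in $HgP$ with the $M$-finite functions on $M_g\backslash M$. Hence each $b$ is bounded, semialgebraic and analytic on $\mathcal O$. The isotypic components $\mathcal B(\sigma)$, $\sigma\in\widehat M$, are finite dimensional.

By the \L ojasiewicz inequality, on a compact subset of $G$ any derivative of $b$ is dominated by a negative power of $f_1\cdots f_r$. So $F_\lambda b$, extended by $0$, is as many times differentiable on $G$ as we wish when the $\Re s_j$ are large.

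Two kinds of differential operators act on functions on $X$. The first are the $z\in\mathcal Z(\fr g)$. We write $z^0\in\C[\fr g]^{\mathbf G}$ for the principal symbol of $z$. The second are attached to polynomials $Q\in\C[\fr q]^H$ by
\[
D_Qu(x)=Q(\partial_Y)\,u(\exp(Y)x)\big|_{Y=0}\qquad(Y\in\fr q).
\]
They preserve left $H$-invariance. They commute with right translations, hence with $\mathcal Z(\fr g)$.

\begin{lemma}\label{eigen}
Let $b\in\mathcal B(\sigma)$.
\smallskip

$i)$ If $z\in\mathcal Z(\fr g)$ has order $d$, then $z(F_\lambda b)=c_\sigma(z,\lambda)F_\lambda b$, where $c_\sigma(z,\lambda)-z^0(\lambda)$ is a polynomial in $\lambda$ of degree $<d$.
\smallskip

$ii)$ $D_Q(F_\lambda b)=F_\lambda b_\lambda$, where $b_\lambda\in\mathcal B(\sigma)$ depends polynomially on $\lambda$.
\end{lemma}

\begin{proof}
On right $N$-invariant functions, $z$ acts through its Harish-Chandra projection to $\mathcal Z(\fr m)\otimes U(\fr a)$. This gives $i)$. For $ii)$, the function $F_{-\lambda}D_Q(F_\lambda b)$ is polynomial in $\lambda$ and has the same covariance properties as $b$.
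\end{proof}

Let $\pi_\lambda$ be the representation of $G$ by left translations on the smooth functions satisfying $\varphi(xan)=a^{-\lambda-2\rho}\varphi(x)$, realized on $\mathcal C^\infty(K)$. Its isotypic components under the right action of $M$ are multiples of principal series. For $\Re\lambda\in C$, the form
\[
\mathcal K^\lambda_b(\varphi)=\int_K F_\lambda(k)\,b(k)\,\varphi(k)\,dk
\]
is $H$-invariant, and $\mathcal K^\lambda_b(\pi_\lambda(x)\varphi)=E(\lambda,b,\varphi)(x)$.

By Lemma A\ref{cont}, for each $\sigma$ there is an entire function $\gamma_\sigma$, without zeros for $\Re\lambda\in C$, such that
\[
\widetilde{\mathcal K}^\lambda_b=\gamma_\sigma(\lambda)\,\mathcal K^\lambda_b\qquad(b\in\mathcal B(\sigma))
\]
extends to an entire family of distributions on $K$. Define
\[
\widetilde E(\lambda,b,\varphi)(x)=\widetilde{\mathcal K}^\lambda_b(\pi_\lambda(x)\varphi).
\]
The $H$-invariance and the identities of Lemma \ref{eigen} pass to $\widetilde E$ by analytic continuation. So, for $K$-finite $\varphi$, the Taylor coefficients of $\widetilde E$ belong to $\mathcal A(X)$.

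For $\lambda$ in a compact set, the distributions $\widetilde{\mathcal K}^\lambda_b$ are uniformly bounded in some $\mathcal C^m$ norm, and $\pi_\lambda$ has uniformly moderate growth. Hence there is a constant $\kappa$ such that, for these $\lambda$,
\begin{equation}\label{growth}
\big|\widetilde E(\lambda,b,\varphi)(\exp(Y)k)\big|\leq \kappa\, e^{\kappa|Y|}\qquad(Y\in\fr v,\ k\in K).
\end{equation}

\section{The critical points of the kernel $F_\lambda$}

\subsection{The real points}

Let $\lambda\in C$. A point $k\in K\cap\mathcal O$ is critical for the restriction of $F_\lambda$ to $K$ when $\xi_\lambda(k)\in\fr s$. Since $\fr s\cap(\lambda+\fr n)=\{\lambda\}$, Lemma \ref{xi} gives
\begin{equation}\label{crit}
k\text{ is critical}\quad\Longleftrightarrow\quad\xi_\lambda(k)=\Ad(k)\lambda\quad\Longleftrightarrow\quad\Ad(k)\lambda\in\fr v .
\end{equation}
Let $\Omega$ be an open double coset. As $F_\lambda$ vanishes on the boundary of $\Omega$, it attains its maximum over $K\cap\Omega$ on a nonempty compact set. In particular $\Omega$ contains a critical point.

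Let $K_\lambda$ be the centralizer of $\lambda$ in $K$. Since $\lambda$ is dominant, $P_\lambda=K_\lambda P$ is a parabolic subgroup.

\begin{proposition}\label{max}
Let $\lambda\in C$, and let $k\in K\cap\Omega$ be critical.
\smallskip

$i)$ The maximum of $F_\lambda$ over $K\cap\Omega$ is attained exactly on $LkM$.
\smallskip

$ii)$ $kK_\lambda\subset LkM$.
\smallskip

$iii)$ $M_k=M\cap k^{-1}Lk$.
\end{proposition}

\begin{proof}
Let $Y=\Ad(k)\lambda\in\fr v$. For $U\in\fr h\cap\fr s$, write $\exp(tU)k=k_ta_tn_t$. By $H$-invariance,
\[
F_\lambda(k_t)=F_\lambda(k)\,e^{-\beta(t)},\qquad \beta(t)=B(\lambda,\log a_t).
\]
Let $v_j$ be an $N$-fixed unit vector of weight $\mu_j$ in a finite dimensional representation, with an inner product for which $K$ is unitary and $\fr s$ is Hermitian. Then
\[
\beta(t)=\sum_j s_j\log\|\exp(tU)kv_j\|,\qquad \Re\langle U'v_j,v_j\rangle=B(U',\mu_j)\quad(U'\in\fr g).
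\]
The second identity is checked separately on $\fr k$, $\fr a$ and $\fr n$. It gives $\beta'(0)=B(U,Y)=0$.

The function $\beta$ is convex, and strictly so unless each $kv_j$ is an eigenvector of $U$. In the latter case $\langle[U,U']kv_j,kv_j\rangle=0$ for all $U'\in\fr g$, so $U$ commutes with each $\Ad(k)\mu_j$, hence with $Y$. Thus $\beta(1)\geq0$, and equality forces $[U,Y]=0$, and then $k_1\in kK_\lambda$.

Every point of $K\cap\Omega$ lies in $Lk_1M$ for some $U$. Hence \emph{every critical point in $\Omega$ is a maximum}, and the maxima lie in $LkK_\lambda$.

By \eqref{crit}, all points of $kK_\lambda\cap\Omega$ are critical, hence maxima. So this set is closed as well as open in $kK_\lambda$. The flag manifold $K_\lambda/M$ is connected, so $kK_\lambda\subset\Omega$. It follows that $H'=H\cap kP_\lambda k^{-1}$ is transitive on the compact manifold $kP_\lambda/P$.

Let $l\exp U\in H'$, with $l\in L$ and $U\in\fr h\cap\fr s$. Then $lk_1\in kK_\lambda$ is a maximum, so $[U,Y]=0$. Hence $\exp U$ and $l$ both belong to $kP_\lambda k^{-1}$, and $l$ fixes $Y$. So $H'$ is the centralizer of $Y$ in $H$, and $L\cap H'$ is a maximal compact subgroup of it. By Lemma A\ref{compact}, $L\cap H'$ is transitive on $kP_\lambda/P$. This proves $ii)$, and $i)$ follows.

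The same lemma shows that $S_0=M\cap k^{-1}Lk$ is a maximal compact subgroup of $S=k^{-1}Hk\cap P$. All the groups here are semialgebraic, so they are closed and have finitely many components. The space $M_k/S_0=S/S_0(S\cap AN)$ is compact, so $S_0$ is transitive on it, again by Lemma A\ref{compact}. Hence it is a point, which is $iii)$.
\end{proof}

Put
\[
\fr v_\Omega=\fr v\cap\{\Ad(k)\lambda,\ k\in K\cap\Omega,\ \lambda\in C\}.
\]
Every $\lambda\in C$ occurs in this set, since critical points exist.

\begin{lemma}\label{open}
The set $\fr v_\Omega$ is open in $\fr v$.
\end{lemma}

\begin{proof}
Let $Y_i\in\fr v$ tend to $\Ad(k)\lambda\in\fr v_\Omega$. Write $Y_i=\Ad(k_i)\lambda_i$ with $k_i\in K$ and $\lambda_i\in\fr a$ dominant. Then $\lambda_i\to\lambda$, and the limit points of $(k_i)$ lie in $kK_\lambda\subset\Omega$. For large $i$ we get $k_i\in\Omega$, then $\lambda_i\in\fr a_X$ by Lemma \ref{xi}, and so $\lambda_i\in C$.
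\end{proof}

\subsection{The complex points}

Let $\mathbf L$ be the Zariski closure of $L$, and let $R=\C[\fr v]^L$. The maximal ideals of $R$ correspond to the closed $\mathbf L$-orbits in $\fr v_\C$.

Equip $\fr q_\C$ with the Hermitian product $\langle\eta,\eta'\rangle=\operatorname{tr}(\eta\eta'^*)$. Call $\eta$ \emph{minimal} if $\langle[U,\eta],\eta\rangle=0$ for all $U\in\fr h$. The theorem of Kempf and Ness \cite{kn} states that the $\mathbf H$-orbit of a minimal vector is closed, and that two minimal vectors in one orbit are conjugate by a unitary matrix in $\mathbf H$.

\begin{proposition}\label{real}
Let $Y\in\fr v$. Let $\eta\in\fr v_\C$ have a closed $\mathbf L$-orbit, and assume that $Q(\eta)=Q(Y)$ for all $Q\in\C[\fr q]^H$.
\smallskip

$i)$ The $\mathbf L$-orbit of $\eta$ contains a real point $Y'\in\fr v$ which is $\mathbf H$-conjugate to $Y$.
\smallskip

$ii)$ If $Y=\Ad(k)\lambda$ with $k\in K\cap\mathcal O$ and $\lambda\in C$, then $Y'=\Ad(k')\lambda$ for some $k'\in K\cap\mathcal O$.
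\end{proposition}

\begin{proof}
Let $Y'$ be a point of least norm in the $\mathbf L$-orbit. Then $\langle[U,Y'],Y'\rangle=0$ for $U\in\fr h\cap\fr k$. The same holds for $U\in\fr h\cap\fr s$, because $\fr k_\C\perp\fr s_\C$. So $Y'$ is minimal. The Hermitian matrix $Y$ is minimal too. Invariants separate closed orbits, so $Y'$ is conjugate to $Y$ by a unitary element of $\mathbf H$. Hence $Y'$ is Hermitian. It is also symmetric, so it is real. This proves $i)$.

For $ii)$, write $Y'=\Ad(k')\lambda'$ with $\lambda'$ dominant. Dominant elements which are $\mathbf G$-conjugate are equal, so $\lambda'=\lambda$. The Lie algebra of $kP_\lambda k^{-1}$ is the sum of the eigenspaces of $\operatorname{ad}Y$ with nonnegative eigenvalues, and together with $\fr h$ it spans $\fr g$. By $i)$ the same is true for $Y'$. So $Hk'P_\lambda$ is open, and it meets the dense set $\mathcal O$. Hence $k'K_\lambda$ meets $\mathcal O$, and $k'$ may be chosen in $\mathcal O$.
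\end{proof}

The ring $\C[\fr a_X]$ is finite over $\C[\fr g]^{\mathbf G}$. So we can fix $z_1,\dots,z_r\in\mathcal Z(\fr g)$, of orders $d_1,\dots,d_r\geq1$, whose symbols have no common zero in $\fr a_{X,\C}\setminus\{0\}$. Put
\[
\mathcal R=\C[z_1,\dots,z_r],\qquad \mathcal R^0=\C[z_1^0,\dots,z_r^0],\qquad \mathbf z^0=(z_1^0,\dots,z^0_r).
\]
Both rings are polynomial rings, which we view as rings of functions on $\C^r$.

\begin{proposition}\label{finite}
Restriction to $\fr v$ embeds $\mathcal R^0$ in $R$, and $R$ is a finite $\mathcal R^0$-module.
\end{proposition}

\begin{proof}
Let $R_1\subset R$ be the image of $\C[\fr q]^H$. By Proposition \ref{real} with $Y=0$, the only closed orbit on which its homogeneous elements of positive degree all vanish is $\{0\}$. As the rings are graded, $R$ is finite over $R_1$.

Fix $\Omega=HgP$. For $Y=\Ad(k)\lambda\in\fr v_\Omega$ we have $Y=\xi_\lambda(k)\in\Ad(H)\xi_\lambda(g)$. So $Q(Y)=Q(\xi_\lambda(g))$ for $Q\in\C[\fr q]^H$. By Lemma \ref{open}, $Q$ vanishes on $\fr v$ if and only if the polynomial $\lambda\mapsto Q(\xi_\lambda(g))$ is zero. This embeds $R_1$ in $\C[\fr a_X]$, and sends $z_j^0|_{\fr v}$ to $z_j^0|_{\fr a_X}$. Since $\C[\fr a_X]$ is finite over its subring $\mathcal R^0$, the proposition follows.
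\end{proof}

\section{The module $\J$}

Fix a finite dimensional representation $(\tau,W)$ of $K$. Let $\mathcal C^\infty(X,\tau)$ be the space of smooth $u:G\to W$ with $u(hxk)=\tau(k)^{-1}u(x)$. By \eqref{mostow}, $u\mapsto u\circ\exp$ identifies it with the space of smooth $L$-equivariant maps $\fr v\to W$.

Let $\J$ be the space of linear forms on $\mathcal C^\infty(X,\tau)$ given by derivatives at $0\in\fr v$. Let $\J_m$ consist of those of order $\leq m$. Taking symbols $\delta\mapsto\delta^0$ gives
\[
\gr\J=(\C[\fr v]\otimes W^*)^L .
\]
This module of covariants is finitely generated and torsion free over the domain $R$.

The operators $z$ and $D_Q$ act on $\J$ by $\delta\mapsto\delta\circ z$ and $\delta\mapsto\delta\circ D_Q$. To compute the effect on symbols, use the local coordinates $H\exp(Y)\exp(U)$ on $X$, with $Y\in\fr v$ and $U\in\fr q\cap\fr k$. The derivatives in $U$ act on $\mathcal C^\infty(X,\tau)$ as operators of order $0$. Hence $z$, and $D_Q$ for homogeneous $Q$, raise the filtration by at most their order. They act on $\gr\J$ as multiplication by $z^0|_{\fr v}$ and by $Q|_{\fr v}$.

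\begin{proposition}\label{torsion}
The $\mathcal R$-module $\J$ is finitely generated and torsion free.
\end{proposition}

\begin{proof}
By Proposition \ref{finite}, $\gr\J$ has both properties over $\mathcal R^0=\gr\mathcal R$. Both pass from a graded module to a filtered one.
\end{proof}

For $c\in\C^r$, write $\J(c)$ and $(\gr\J)(c)$ for the fibres of these modules at $c$. They are compared by means of the Rees module $\widetilde\J=\bigoplus_m\hbar^m\J_m$, which is finitely generated over the polynomial ring $\C[\hbar^{d_1}z_1,\dots,\hbar^{d_r}z_r,\hbar]$. Put $t\cdot c=(t^{d_j}c_j)_j$. The fibre of $\widetilde\J$ at $(c,\hbar)\in\C^{r+1}$ is
\[
\J(\hbar^{-1}\cdot c)\quad\text{if }\hbar\neq0,\qquad\qquad(\gr\J)(c)\quad\text{if }\hbar=0 .
\]
Suppose the symbols of $\delta_1,\dots,\delta_n$, where $\delta_i\in\J_{m_i}$, form a basis of $\gr\J$ near $c$. As $\hbar$ is not a zero divisor, the $\hbar^{m_i}\delta_i$ then form a basis of $\widetilde\J$ near $(c,0)$. In particular the three modules have the same rank $n$.

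We now evaluate $\J$ on Eisenstein integrals. For $b\in\mathcal B(\sigma)$ and $w\in W$, let
\[
E(\lambda,b,w)(x)=\int_K(F_\lambda b)(xk)\,\tau(k)w\,dk ,
\]
and let $\widetilde E(\lambda,b,w)\in\mathcal C^\infty(X,\tau)$ be the normalized family. It vanishes identically except for finitely many $\sigma$. Its eigenvalue under $(z_1,\dots,z_r)$ is $\mathbf c_\sigma(\lambda)=(c_\sigma(z_j,\lambda))_j$.

The leading terms of $\mathbf c_\sigma$ form a homogeneous system of parameters. So $\mathbf c_\sigma:\fr a_{X,\C}\to\C^r$ is a finite map, and it makes $\C[\fr a_X]$ a free $\mathcal R$-module. Consequently the space $Hol(\fr a_{X,\C})$ of entire functions is a free $Hol(\C^r)$-module, with the same finite basis. Let $b$ and $w$ run through bases of the relevant spaces $\mathcal B(\sigma)$ and of $W$. We obtain an $\mathcal R$-linear map
\[
\Phi:\J\longrightarrow\bigoplus_{\sigma,b,w}Hol(\fr a_{X,\C})\simeq Hol(\C^r)^{n'},\qquad \Phi(\delta)=\Big(\lambda\mapsto\delta\big(\widetilde E(\lambda,b,w)\big)\Big)_{\sigma,b,w}.
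\]
Let $\Phi_c:\J(c)\to\C^{n'}$ be the map induced on the fibre at $c$. Two properties will be used.
\smallskip

$\bullet$ If the class of $\delta$ lies in $\ker\Phi_c$, then $\delta(\widetilde E(\lambda,b,w))=0$ whenever $b\in\mathcal B(\sigma)$ and $\mathbf c_\sigma(\lambda)=c$.
\smallskip

$\bullet$ The space $\ker\Phi_c$ is stable under every $D_Q$, by Lemma \ref{eigen} $ii)$.

\section{The closure theorem}

\subsection{The generic case}

The following lemma is the only asymptotic estimate needed.

\begin{lemma}\label{laplace}
Let $\lambda_0\in C$, let $k\in K\cap\Omega$ be critical for $F_{\lambda_0}$, and let $Y=\Ad(k)\lambda_0$. Let $\lambda_t=t\lambda_0+\nu+o(1)$ in $\fr a_{X,\C}$, as $t\to+\infty$. Let $b\in\mathcal B$ be supported in $\Omega$, and let $\delta\in\J_d$. Then
\[
\lim_{t\to+\infty}\ \frac{t^{-d}\,\delta\big(E(\lambda_t,b,w)\big)}{\int_{K\cap\Omega}F_{t\lambda_0}(k')\,dk'}
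=F_\nu(k)\int_M\big\langle\delta^0(Y),\tau(km)w\big\rangle\,b(km)\,dm .
\]
\end{lemma}

\begin{proof}
For large $t$ we may differentiate under the integral sign. The numerator then takes the form $\int_{K\cap\Omega}F_{t\lambda_0}\,\psi_t$. By Lemma \ref{xi}, $\psi_t$ converges locally uniformly on $K\cap\Omega$ to
\[
\psi(k')=F_\nu(k')\,\big\langle\delta^0(\operatorname{pr}_{\fr v}\xi_{\lambda_0}(k')),\tau(k')w\big\rangle\,b(k') .
\]
By the \L ojasiewicz inequality, $|\psi_t|\leq\kappa F_{-\kappa\lambda_0}$ with $\kappa$ independent of $t$.

Outside any neighborhood of $LkM$, the function $F_{\lambda_0}$ is bounded away from its maximum, by Proposition \ref{max} $i)$. So the contribution of that region to the quotient tends to $0$. The probability measures proportional to $F_{t\lambda_0}dk'$ are $L\times M$-invariant, so they converge to the invariant probability measure on $LkM$. Finally $\psi$ is left $L$-invariant, and $\xi_{\lambda_0}(km)=Y$ by \eqref{crit}. This gives the formula.
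\end{proof}

\begin{proposition}\label{generic}
There is a point $c\in\C^r$, near which $\J$ is free, such that $\Phi_c$ is injective.
\end{proposition}

\begin{proof}
Assume the contrary. Since $\mathbf z^0(C)$ is Zariski dense in $\C^r$, we can choose $\lambda_0\in C$ such that $c_0=\mathbf z^0(\lambda_0)$ satisfies the conclusions of Lemma A\ref{cov} and is a regular value of $\mathbf z^0$ on $\fr a_{X,\C}$. Let $k_0$ be a critical point of $F_{\lambda_0}$, and let $Y_0=\Ad(k_0)\lambda_0$.

Let $\eta_1,\dots,\eta_s$ represent the closed $\mathbf L$-orbits on which $\mathbf z^0=c_0$. Choose $Q\in\C[\fr q]^H$, not necessarily homogeneous, such that $Q(\eta_i)\neq Q(Y_0)$ whenever some $H$-invariant polynomial separates $\eta_i$ from $Y_0$. If $Q=\sum Q_d$ is its decomposition by degree, put $\widetilde D=\sum\hbar^dD_{Q_d}$. This is an endomorphism of $\widetilde\J$, which reduces to multiplication by $Q$ for $\hbar=0$.

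\begin{lemma}\label{root}
For large real $t$, the operator $\widetilde D$ on the fibre at $(c_0,1/t)$ has an eigenvector in $\ker\Phi_{t\cdot c_0}$ whose eigenvalue tends to $Q(Y_0)$ as $t\to+\infty$.
\end{lemma}

\begin{proof}
Let $\Delta(c,\hbar,T)$ be the characteristic polynomial of $\widetilde D$. Its coefficients are polynomials in $(c,\hbar)$, because they are rational and integral over a normal ring. After tensoring with the fraction field of $\mathcal R^0$, the module $\gr\J$ becomes a vector space over the fraction field of $R$. So $\Delta(c,0,T)$ is a power of the irreducible minimal polynomial $\Pi(c,T)$ of $Q|_{\fr v}$ over $\mathcal R^0$. Note that $\Pi(c_0,Q(Y_0))=0$.

Let $\mathcal U\subset\C^{r+1}$ be the Zariski open set where $\hbar\neq0$ and $\widetilde\J$ is locally free. Outside a proper analytic subset of $\mathcal U$, the kernels of the maps $\Phi_{\hbar^{-1}\cdot c}$ form a holomorphic vector bundle stable under $\widetilde D$. By our assumption its rank is at least $1$.

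Let $\Delta_1(c,\hbar,T)$ be the characteristic polynomial of $\widetilde D$ on this bundle. Its roots are roots of $\Delta$, so its coefficients have polynomial growth. By the theorems of Riemann and Liouville they are polynomials, and $\Delta_1$ divides $\Delta$. Hence $\Delta_1(c,0,T)$ is a positive power of $\Pi$. Therefore $\Delta_1(c_0,1/t,T)$ has a root tending to $Q(Y_0)$.

For large $t$ the point $(c_0,1/t)$ lies in $\mathcal U$. Approach it by points where the bundle is defined, and take a limit of unit eigenvectors. This gives the required eigenvector.
\end{proof}

Take a basis $\hbar^{m_i}\delta_i$ of $\widetilde\J$ near $(c_0,0)$, as in section 4. Represent these eigenvectors by
\[
\delta_t=\sum_i x_i(t)\,t^{-m_i}\delta_i\in\J,\qquad\sum_i|x_i(t)|^2=1 .
\]
Along a sequence $t\to+\infty$, the $x_i(t)$ converge to limits $x_i$. The covariant $p=\sum x_i\delta_i^0$ is nonzero in $(\gr\J)(c_0)$, and $(Q-Q(Y_0))\,p=0$ in that fibre. We show that $p(\eta_i)=0$ for every $i$, which contradicts Lemma A\ref{cov}.

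This is clear if $Q(\eta_i)\neq Q(Y_0)$. Otherwise, by the choice of $Q$ and Proposition \ref{real}, we may take $\eta_i=Y=\Ad(k)\lambda_0\in\fr v$, with $k\in K$ in some open double coset $\Omega$.

Let $b\in\mathcal B(\sigma)$ be supported in $\Omega$. The equations $\hbar^{d_j}c_\sigma(z_j,\zeta/\hbar)=c_{0,j}$ are polynomial in $(\zeta,\hbar)$, and for $\hbar=0$ they read $\mathbf z^0(\zeta)=c_0$. By the implicit function theorem they have a holomorphic solution $\zeta(\hbar)$ with $\zeta(0)=\lambda_0$. So $\lambda_t=t\zeta(1/t)$ satisfies
\[
\mathbf c_\sigma(\lambda_t)=t\cdot c_0,\qquad\lambda_t=t\lambda_0+\nu+o(1)
\]
for some $\nu$. For large $t$ we have $\gamma_\sigma(\lambda_t)\neq0$, hence $\delta_t(E(\lambda_t,b,w))=0$. Apply Lemma \ref{laplace} to each $\delta_i$ to get
\begin{equation}\label{limit}
\int_M\big\langle p(Y),\tau(km)w\big\rangle\,b(km)\,dm=0 .
\end{equation}
By linearity, \eqref{limit} holds for every $b\in\mathcal B$ supported in $\Omega$.

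The function $m\mapsto\langle p(Y),\tau(km)w\rangle$ is $M$-finite. It is left invariant under $M\cap k^{-1}Lk$, because $p$ is $L$-equivariant and $kMk^{-1}$ fixes $Y$. This group is $M_k$, by Proposition \ref{max} $iii)$. So we may choose $b$ such that $b(km)$ is the complex conjugate of this function. Then \eqref{limit} shows that the function is zero. As $w$ is arbitrary, $p(Y)=0$.
\end{proof}

\subsection{The singular case}

\begin{proof}[Proof of Theorem \ref{closure}]
A function in $\mathcal A(X)$ is a component of a $\mathcal Z(\fr g)$-finite function $u\in\mathcal C^\infty(X,\tau)$, for a suitable $\tau$. Splitting $u$ into a finite sum, we may assume that it is killed by $\fr m_c^{\,e}$, where $\fr m_c\subset\mathcal R$ is the maximal ideal of a point $c\in\C^r$ and $e\geq1$. Then $\delta\mapsto\delta(u)$ is a linear form on $\J/\fr m_c^{\,e}\J$.

Let $\mathcal H$ be the ring of holomorphic germs at $c$, and let $\J'=\J\otimes_{\mathcal R}\mathcal H$. By Proposition \ref{torsion}, $\J$ embeds in a free $\mathcal R$-module. As $\mathcal H$ is flat over $\mathcal R$, the module $\J'$ is torsion free, of rank $n$.

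By Proposition \ref{generic}, there are $n$ elements of $\J$ whose images under $\Phi$ have a nonzero $n\times n$ minor. This minor is an entire function, so its germ at $c$ is nonzero. Thus $\Phi:\J'\to\mathcal H^{n'}$ has rank $n$. Its kernel is therefore a torsion module, hence zero.

By the Artin--Rees lemma, there is an integer $e'$ such that
\[
\Phi^{-1}\big(\fr m_c^{\,e'}\mathcal H^{n'}\big)\subset\fr m_c^{\,e}\J' .
\]
Since $\J'/\fr m_c^{\,e}\J'=\J/\fr m_c^{\,e}\J$, there is a linear form $\ell$ on $(\mathcal H/\fr m_c^{\,e'}\mathcal H)^{n'}$ such that
\[
\delta(u)=\ell(\Phi(\delta))\qquad\text{for all }\delta\in\J .
\]
In terms of the variable $\lambda$, the form $\ell$ is a finite linear combination of derivatives at the points of the finite sets $\mathbf c_\sigma^{-1}(c)$. So there is a finite sum $u'$ of Taylor coefficients of the families $\widetilde E(\lambda,b,w)$ such that $\delta(u)=\delta(u')$ for all $\delta\in\J$.

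This means that $u\circ\exp$ and $u'\circ\exp$ have the same Taylor series at $0\in\fr v$. Both functions are analytic, because $u$ and $u'$ are $K$-finite and $\mathcal Z(\fr g)$-finite. So they agree on $\fr v$, and $u=u'$ by \eqref{mostow}. The components of $\widetilde E(\lambda,b,w)$ are Eisenstein integrals in which $\varphi$ is a matrix coefficient of $\tau$. The theorem follows.
\end{proof}

\section{Invariant forms and the horospherical transform}

\subsection{Invariant forms}

Fix $\lambda_0$, an integer $e\geq1$ and a finite set of right $M$-types. Consider the germs at $\lambda_0$ of holomorphic maps $\lambda\mapsto\varphi_\lambda\in\mathcal C^\infty(K)$ having these $M$-types, modulo the germs vanishing to order $e$. The group $G$ acts by $(x\varphi)_\lambda=\pi_\lambda(x)\varphi_\lambda$. This representation is induced from a finite dimensional representation of $P/N$. It carries the continuous $H$-invariant forms
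\[
\varphi\longmapsto\partial^\alpha_\lambda\,\widetilde{\mathcal K}^\lambda_b(\varphi_\lambda)\big|_{\lambda=\lambda_0}\qquad(|\alpha|<e).
\]
A finite direct sum of such representations is a \emph{thickened principal series}. A sum of such forms on it will be called a \emph{derived form}.

\begin{theorem}\label{forms2}
Let $T$ be a continuous $H$-invariant form on a Casselman--Wallach representation $V$, and let $V^T$ be the largest submodule of $V_K$ on which $T$ vanishes. There are a thickened principal series $I$, a derived form $\mathcal K$ on $I$, a submodule $I'\subset I_K$ and a surjective $(\fr g,K)$-map $q:I'\to V_K/V^T$ such that $\mathcal K=T\circ q$ on $I'$.
\end{theorem}

\begin{proof}
Consider the map $m_T:V_K\to\mathcal A(X)$ given by $m_T(v)(x)=T(xv)$. Its kernel is $V^T$, by analyticity. Apply Theorem \ref{closure} to the images of a finite set of generators of $V_K$. For each Taylor coefficient that occurs, take one summand and the corresponding form. We get $I$ and $\mathcal K$ such that the image of $m_{\mathcal K}:I_K\to\mathcal A(X)$ contains these functions, hence contains $m_T(V_K)$.

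Let $I'$ be the inverse image of $m_T(V_K)$ under $m_{\mathcal K}$, and let $q=m_T^{-1}\circ m_{\mathcal K}$. Evaluation at $x=1$ gives $\mathcal K=T\circ q$.
\end{proof}

Theorem \ref{forms} is the case where $V$ is irreducible. Symmetry breaking operators $V_1\to V_2$, for a pair $G_1\supset G_2$, correspond to $G=G_1\times G_2$, $H=G_2$ and $V=V_1\widehat\otimes V_2^\vee$.

For trilinear forms, let $G_1$ be $SO_0(1,n)$ or its spin cover, with $n\geq3$. Take $G=G_1^3$ and let $H$ be the diagonal. There is a single open orbit, made of the triples $(x,y,z)$ of distinct points of the sphere. For $f_1,f_2,f_3$ one can take the Lorentz products of the corresponding isotropic vectors. On $K$ these are, up to a constant, $|y-z|^2$, $|z-x|^2$ and $|x-y|^2$. The stabilizer $M_g$ is $SO(n-2)$ or its spin cover. So the functions $b$ are the matrix coefficients of the $M_g$-invariant forms on the products $\sigma_1\otimes\sigma_2\otimes\sigma_3$.

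\begin{corollary}
Every continuous invariant trilinear form on three irreducible Casselman--Wallach representations of $G_1$ is obtained from the normalized kernels
\[
|x-y|^{\alpha_3}\,|y-z|^{\alpha_1}\,|z-x|^{\alpha_2}\;b
\]
by differentiating in $(\alpha_1,\alpha_2,\alpha_3)$, taking a finite sum, restricting to a submodule and passing to a quotient.
\end{corollary}

\subsection{The horospherical transform}

The Schwartz space $\mathcal S(X)$ consists of the smooth functions whose derivatives under $U(\fr g)$ are all $O(e^{-\kappa|Y|})$ for every $\kappa$, in the coordinates \eqref{mostow}. It is a nuclear Fr\'echet space, and $\mathcal C_c^\infty(X)$ is dense in it. The invariant measure $dx$ grows at most exponentially in $|Y|$.

\begin{theorem}\label{fourier}
Let $\psi\in\mathcal S(X)$, and assume that
\[
\int_X\psi(x)\,(F_\lambda b)(xk)\,dx=0\qquad\text{for all }\lambda\in C,\ b\in\mathcal B,\ k\in K .
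\]
Then $\psi=0$.
\end{theorem}

\begin{proof}
By \eqref{growth}, the function $\lambda\mapsto\int_X\psi\,\widetilde E(\lambda,b,\varphi)\,dx$ is entire. It vanishes on $C$, so all its Taylor coefficients vanish. By Theorem \ref{closure}, \eqref{growth} and Cauchy's estimates, every $u\in\mathcal A(X)$ grows at most exponentially and satisfies $\int_X\psi u\,dx=0$.

Decompose $L^2(X)=\int^\oplus V_\omega\,d\omega$ into irreducible representations. As $\mathcal S(X)$ is nuclear, the Gelfand--Kostyuchenko theorem (see \cite{b}) applies. It gives, for almost every $\omega$, a continuous $G$-map $p_\omega:\mathcal S(X)\to V_\omega$ such that $\|\psi\|^2=\int\|p_\omega\psi\|^2d\omega$.

For a $K$-finite vector $v\in V_\omega$, the distribution $\langle p_\omega(\cdot),v\rangle$ is $K$-finite and $\mathcal Z(\fr g)$-finite. By elliptic regularity it is given on $\mathcal C_c^\infty(X)$ by a function $u\in\mathcal A(X)$. By density the same formula holds on $\mathcal S(X)$. Hence $p_\omega\psi=0$ for almost every $\omega$, and $\psi=0$.
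\end{proof}

The function $F_\lambda b$ is supported in $H\backslash\mathcal O$. This open set is fibred by the horospheres $H\backslash HgN$, on which $F_\lambda b$ is constant, and $dx$ disintegrates into $N$-invariant measures on them. So, if $\psi$ has integral zero over all the horospheres $H\backslash HgNk$, Fubini's theorem gives the hypothesis of Theorem \ref{fourier}. This proves Theorem \ref{radon}.

\section*{Appendix}

\subsection*{A1. Analytic continuation}

We recall the argument of Atiyah \cite{a} and Bernstein--Gelfand in the form needed above (compare \cite{gss,f}).

\begin{lemma*}\label{cont}
Let $b\in\mathcal B$. There is a finite product $\gamma$ of factors $\Gamma(n_1s_1+\dots+n_rs_r+1)^{-1}$, with $n_j\in\mathbb N$, such that $\gamma(\lambda)\mathcal K_b^\lambda$ extends to an entire family of distributions on $K$.
\end{lemma*}

\begin{proof}
The graph of $b$ over $K\cap\mathcal O$ is a bounded semialgebraic set of pure dimension $\dim K$. By Hironaka's theorem, its Zariski closure has a resolution on which the $f_j$, the polynomials defining the graph and the Jacobian of the projection to $K$ have normal crossings. With a finite partition of unity, $\mathcal K^\lambda_b(\varphi)$ becomes a finite sum of integrals
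\[
\int_{y_i>0}\ \prod_iy_i^{\,l_i(s)}\,\chi(y,s)\,\varphi(k(y))\,dy .
\]
Here $k(y)$ is smooth, $\chi$ is smooth and compactly supported in $y$ and entire in $s$, and the $l_i$ are linear forms with coefficients in $\mathbb N$. It remains to recall that $y_+^{\,l}/\Gamma(l+1)$ is entire in $l$.
\end{proof}

For $\gamma_\sigma$ one takes the product of these functions over a basis of $\mathcal B(\sigma)$.

\subsection*{A2. Compact homogeneous spaces}

\begin{lemma*}\label{compact}
Let $S_1$ be a closed subgroup of a Lie group $S_2$. Assume that both have finitely many components and that $S_2/S_1$ is compact. Then every maximal compact subgroup of $S_2$ is transitive on $S_2/S_1$, and meets $S_1$ in a maximal compact subgroup.
\end{lemma*}

\begin{proof}
This is classical. Choose maximal compact subgroups $K_1\subset K_2$ of $S_1$ and $S_2$. Each $K_i$ is a deformation retract of $S_i$. So the inclusion $K_2/K_1\to S_2/S_1$ is a homotopy equivalence of closed manifolds. The two manifolds then have the same dimension and the same components, so they are equal. Thus $S_2=S_1K_2$, and every maximal compact subgroup of $S_2$ is conjugate to $K_2$ by an element of $S_1$.
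\end{proof}

\subsection*{A3. The generic fibres of a module of covariants}

\begin{lemma*}\label{cov}
For $c$ outside a proper algebraic subset of $\C^r$, the module $\gr\J$ is free near $c$, and an element of $(\gr\J)(c)$ is zero as soon as it vanishes on all the closed $\mathbf L$-orbits on which $\mathbf z^0=c$.
\end{lemma*}

\begin{proof}
A finitely generated module is generically free. Let $p_1,\dots,p_l\in\gr\J$ be a basis over the fraction field of $R$. For an invariant Hermitian product on $W^*$, their Gram matrix is a polynomial on $\fr v$ with entries in $R$. If its determinant were zero, some nontrivial combination $\sum a_ip_i$ with $a_i\in R$ would be orthogonal to itself at every real point, hence zero. So the determinant is nonzero. At a complex point $\eta$ where it does not vanish, the vectors $p_i(\eta)$ are independent.

Choose a nonzero multiple $a\in R$ of this determinant such that $a\cdot\gr\J\subset\sum Rp_i$. By Proposition \ref{finite}, the generic fibre of $\operatorname{Spec}R\to\C^r$ is finite and reduced, and avoids the zeros of $a$. For such a fibre, $(\gr\J)(c)$ is the direct sum of the fibres of the $R$-module $\gr\J$ at its points $\eta$. Each of these is spanned by the $p_i$, so it embeds in $W^*$ by evaluation at $\eta$.
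\end{proof}

\end{document}
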